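\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}

\title{Letting Faltings' Garden Grow Wild}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be an irreducible plane curve with arbitrary singularities, and let $Y\to\PP^2$ be a finite Galois cover, \'etale outside $D$. We show that integral points on $\PP^2\setminus D$ are not Zariski-dense if the Galois group has no fixed point on $Y$, and that they are finite in number if the group is not generated by two point stabilizers. This replaces the genericity and positivity hypotheses in theorems of Faltings, Zannier, Levin and Vojta by conditions on a finite group. For the branch curve of a generic cover of degree $n$ we obtain non-density when $n\ge4$ and finiteness when $n\ge5$; the second bound is sharp. For general projections of smooth surfaces of degree at least $3$, non-density always holds, and finiteness fails only for the cubic scroll.
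\end{abstract}

\maketitle

Faltings \cite{F} proved that $\PP^2\setminus D$ has finitely many integral points when $D$ is the branch curve of a generic projection $X\to\PP^2$ given by a sufficiently positive line sheaf. Zannier \cite{Z} applied the method of Corvaja and Zannier \cite{CZ} to the same question. He obtained finiteness under other numerical conditions, which hold for instance when $X$ has nonnegative Kodaira dimension, and he treated hypersurfaces by means of the unit equation. Vojta \cite[Theorem 2.6]{V} derived Faltings' result from a theorem of Evertse and Ferretti (see also \cite{RV2}). His theorem involves an ampleness parameter $\alpha$, necessarily smaller than the degree $n$ of the projection, and gives non-density for $\alpha>6$ and finiteness for $\alpha>8$. Levin \cite[\S13]{Le} dispensed with the condition on $\alpha$, while retaining Faltings' hypotheses on jets, which force $n\ge9$. More recently Chen, Garcia-Fritz, Mathur and Pasten \cite{CGMP} have used moduli of pointed curves to treat covers that embed into families of curves; their examples include many dual curves.

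The main theorem of this note, Theorem \ref{main}, applies to any Galois cover $Y\to\PP^2$ branched along an irreducible curve $D$. It gives non-density as soon as no point of $\PP^2$ is totally ramified, and finiteness as soon as no two point stabilizers generate the Galois group. There is no parameter $\alpha$, the group need not be a symmetric group, and nothing is assumed about the singularities of $D$ or of $Y$.

The diophantine input is the theorem of Ru and Vojta \cite{RV1}. As in the work of Corvaja, Zannier and Levin, one has to show that each boundary component of $Y$ is small in comparison with the whole boundary. We show that this follows from two bounds on the singularities of $D$ that hold for every plane curve.

For generic covers the outcome is non-density for $n\ge4$ and finiteness for $n\ge5$ (Theorem \ref{generic}), and finiteness can fail for $n=4$. For general projections of smooth surfaces the question is answered in every degree (Theorem \ref{proj}). What we cannot do is treat all covers with a totally ramified point. That would include every smooth curve of degree at least $4$, and our results leave open even the generic triple planes whose branch curve has degree $d$ and at least $2d^2/9$ cusps.

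Section 1 fixes the geometric notation, and Section 2 proves the main theorem. Section 3 deals with generic covers of low degree, and Section 4 gives the corresponding statements for holomorphic curves.

\section{The Geometric Setting}

Varieties are defined over a number field contained in $\mathbb C$, except in Section 4, and geometric terms refer to the associated complex varieties. We say that integral points on a variety are \emph{degenerate} (resp.\ \emph{finite}) if, for every number field $k$ of definition and every finite set $S$ of places containing the archimedean ones, each set of $\OO_{k,S}$-integral points is not Zariski-dense (resp.\ is finite). We may therefore enlarge $k$ and $S$ freely.

Throughout, $D\subseteq\PP^2$ is a reduced curve of degree $d$. A \emph{Galois cover} is a finite Galois morphism $\pi\colon Y\to\PP^2$, with $Y$ normal and irreducible, that is \'etale over $\PP^2\setminus D$. Let $G$ be its group, $G_y$ the stabilizer of $y\in Y$, and $K_p=\#\pi^{-1}(p)$. By the Chevalley--Weil theorem \cite[\S4.2]{S}, integral points on $\PP^2\setminus D$ lift to integral points on $Y\setminus\pi^{-1}(D)$ over a fixed finite extension.

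Each irreducible component $Z$ of $\pi^{-1}(D)$ has a cyclic inertia group. Its \emph{meridian} $\sigma_Z$ is the generator that acts on the conormal line of $Z$ by $\exp(2\pi\sqrt{-1}/|\langle\sigma_Z\rangle|)$. We have $\sigma_{gZ}=g\sigma_Zg^{-1}$, so the meridians over one component of $D$ form a conjugacy class. All the meridians together generate $G$, by purity and the simple connectedness of $\PP^2$.

Let $\psi\colon W\to\PP^2$ be obtained by blowing up points as long as the strict transform of $D$ is singular or the total transform fails to have normal crossings. Denote the centers by $p_i$. Let $m_i\ge1$ be the multiplicity of the strict transform of $D$ at $p_i$. Let $E_i$ and $E_i^*$ be the strict and total transforms on $W$ of the exceptional curve of $p_i$. If $\wt D$ is the strict transform of $D$ on $W$, then
\[
\psi^*D=\wt D+\sum m_iE_i^*,\qquad E_i^*\cdot E_j^*=-\delta_{ij}.
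\]
For a singular point $p$ of $D$ put
\[
s_p=\sum_{p_i\text{ over }p}m_i^2 .
\]

Let $\wt\pi\colon\wt Y\to W$ be the normalization of $W$ in the function field of $Y$. It dominates $Y$. Locally $\wt\pi$ is a quotient of a Kummer cover $(u,w)\mapsto(u^\ell,w^\ell)$, so the inverse image of $\wt D$ is locally irreducible. Hence the connected components $\wt Z$ of the Cartier divisor $\wt\pi^*\wt D$, taken with their multiplicities, correspond to the irreducible components $Z$ of $\pi^{-1}(D)$. If $\Theta$ is a divisor supported on $\psi^{-1}(p)$ and $\pi(y)=p$, we write $\Theta_y$ for the part of $\wt\pi^*\Theta$ lying over $y$. These $K_p$ parts are disjoint and conjugate, so
\begin{equation}\label{part}
\Theta_y^2=|G|\,\Theta^2/K_p .
\end{equation}

A finite morphism $f\colon X\to\PP^2$ of degree $n$, with $X$ normal and irreducible and with branch curve $D$, is \emph{simply branched} if a general point of each component of $D$ has $n-1$ preimages. The group of its Galois closure is transitive and generated by transpositions, so it is $\mathcal S_n$. We call $f$ \emph{generic} if moreover $X$ is smooth, $D$ is irreducible with only nodes and ordinary cusps, and the ramification is as follows.
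\begin{itemize}
\item Over a smooth point of $D$ there is one ramification point, and over a node there are two. At each of them $f$ is locally the projection of $\{z^2=u\}$ to the $(u,w)$-plane.
\item Over a cusp there is one ramification point, where $f$ is locally the projection of $\{z^3+uz+w=0\}$ to the $(u,w)$-plane.
\end{itemize}
These are the covers considered by Faltings. A general linear projection of any smooth surface of degree at least $2$ is generic \cite[Theorem 1.1]{CF}.

For a generic cover, $\pi^{-1}(D)$ is the union of the fixed curves $Z_{ij}$ of the transpositions. With $A_i=\sum_{j\ne i}Z_{ij}$ and $M=\sum A_i$, the hypothesis in \cite{V} is that every $M-\alpha A_i$ is ample. Vojta states his theorem for an abstract configuration of effective divisors $Z_{ij}$, and in that generality his constants cannot be lowered. Indeed, let $Z_{12},Z_{34},Z_{56}$ be general lines in $\PP^2$ and let the other $Z_{ij}$ be zero. Then any $\alpha<6$ is allowed, and integral points are potentially dense. With a fourth line $Z_{78}$ any $\alpha<8$ is allowed, and finiteness fails. We shall therefore make essential use of the fact that $Y$ covers the plane.

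\section{The Theorem}

We begin with the General Theorem of Ru and Vojta \cite{RV1}. For a big Cartier divisor $N$ and a nonzero effective Cartier divisor $\Gamma$ on a projective variety, let
\[
\beta(N,\Gamma)=\liminf_{\ell\to\infty}\frac{\sum_{m\ge1}h^0(\ell N-m\Gamma)}{\ell\,h^0(\ell N)} .
\]
This extends by homogeneity to $\mathbb Q$-divisors $N$.

\begin{theorem}[Ru--Vojta]\label{RV}
Let $V$ be a projective variety over a number field $k$, let $N$ be big, and let $\Gamma_1,\dots,\Gamma_r$ be nonzero effective Cartier divisors that intersect properly. For every finite set $S$ of places and every $\epsilon>0$,
\[
\sum_j\beta(N,\Gamma_j)\,m_S(x,\Gamma_j)\le(1+\epsilon)h_N(x)
\]
for all $x\in V(k)$ outside a proper Zariski-closed subset.
\end{theorem}

A normal surface is Cohen--Macaulay. So on such a surface the $\Gamma_j$ intersect properly if no two have a common component and no three have a common point. We use the theorem in the following form, in the spirit of \cite{CZ}.

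\begin{lemma}\label{crit}
Let $\Gamma_1,\dots,\Gamma_r$ be as above, on a normal projective surface $V$. Let $N=\sum c_j\Gamma_j$, with positive rational $c_j$, be nef with $N^2>0$. Suppose that for each $j$ there are a $\mathbb Q$-Cartier divisor $\Gamma_j^\sharp\ge\Gamma_j$ and a number $T_j>0$ such that
\[
T_j\,N\cdot\Gamma_j^\sharp\le N^2\qquad\text{and}\qquad\int_0^{T_j}(N-t\Gamma_j^\sharp)^2\,dt>c_jN^2 .
\]
Then integral points on $V\setminus\Supp N$ are degenerate.
\end{lemma}

\begin{proof}
For rational $0\le t<T_j$ we have $N\cdot(N-t\Gamma_j^\sharp)>0$. By Riemann--Roch on a desingularization,
\[
h^0(\ell N-\ell t\Gamma_j)\ge h^0(\ell N-\ell t\Gamma_j^\sharp)\ge\tfrac12\ell^2(N-t\Gamma_j^\sharp)^2+O(\ell)
\]
for large divisible $\ell$. Also $h^0(\ell N)\sim\frac12\ell^2N^2$, and $h^0(\ell N-m\Gamma_j)$ decreases with $m$. Passing to Riemann sums gives $\beta(N,\Gamma_j)>c_j$.

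Choose $\epsilon>0$ with $\beta(N,\Gamma_j)\ge(1+2\epsilon)c_j$ for all $j$. On a set of integral points we have $h_N(x)=\sum c_jm_S(x,\Gamma_j)+O(1)$. Theorem \ref{RV} then shows that $h_N$ is bounded on this set, outside a proper closed subset. Since $N$ is big, the set is not dense.
\end{proof}

Next come the two bounds on singularities. Call a center $p_i$ a \emph{satellite} if it lies on two of the earlier exceptional curves. Let $b$ be a branch of $D$ at a singular point, with multiplicity $m_b$, and let $m_{b,i}$ be the multiplicity of its strict transform at $p_i$. The intersection number of that strict transform with the reduced exceptional divisor is $m_b$ after the first blow-up and $1$ at the end. It drops by $m_{b,i}$ at a satellite and is unchanged at other centers. Thus
\begin{equation}\label{sat}
\sum_{p_i\text{ satellite}}m_{b,i}=m_b-1 .
\end{equation}
If $m_i=1$ and $p_i$ is not a satellite, then the strict transform of $D$ is tangent to an exceptional curve at $p_i$, and the next center on it is a satellite of multiplicity one. Hence, along each branch,
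\begin{equation}\label{ones}
\#\{i:m_i=1\}\le2\,\#\{i:m_i=1,\ p_i\text{ satellite}\}.
\end{equation}

\begin{lemma}\label{total}
Let $D'$ be an irreducible component of $D$, of degree $d'$, whose strict transform has multiplicity $m_i'$ at $p_i$. Then $\sum_i(m_i')^2\le2d'(d-1)$.
\end{lemma}

\begin{proof}
If $m_i\ge2$ then $(m_i')^2\le2m_i'(m_i-1)$. By \eqref{sat} and \eqref{ones}, the centers with $m_i=1$ contribute at most $2\sum_b(m_b-1)$, where $b$ runs over the branches of $D'$. Let $g$ be the geometric genus of $D'$. The genus formula and B\'ezout's theorem give
\[
\sum m_i'(m_i-1)=(d'-1)(d'-2)-2g+d'(d-d').
\]
The Riemann--Hurwitz formula, applied to projection from a general point, gives $\sum_b(m_b-1)\le2g-2+2d'$. The two right-hand sides add up to $d'(d-1)$.
\end{proof}

The next lemma comes from the signature of a double cover. For singularities of type $A_k$ this way of obtaining a bound is classical.

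\begin{lemma}\label{single}
For every singular point $p$ of $D$ we have $s_p<\frac{27}{16}d^2$.
\end{lemma}

\begin{proof}
Choose affine coordinates with origin $p$, such that the line at infinity is transversal to $D$, and let $g(x,y)=0$ be the equation of $D$. Let $m$ be the multiplicity of $D$ at $p$ and $r$ the number of branches there. All sums below run over the centers over $p$.

The singularity $z^2=g(x,y)$ has Milnor number $\mu=\sum m_i(m_i-1)-r+1$ \cite[\S10]{M}. By the formulas for the canonical resolution of a double cover \cite[III.7, V.22]{BHPV}, its geometric genus satisfies $2p_g=\sum k_i(k_i-1)$, where $k_i=\lfloor m_i^*/2\rfloor$. Here $m_i^*$ is the multiplicity at $p_i$ of the branch curve of the normalized double cover, which consists of the strict transform of $D$ and some exceptional curves. So $m_i^*\le m_i+2$, and $m_i^*\le m_i+1$ unless $p_i$ is a satellite. By Durfee's formula \cite{Du}, the intersection form of the Milnor fibre has negative index $\mu_-=\mu-2p_g$. Therefore
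\[
\mu_-=\sum b_i-r+1,\qquad b_i=m_i(m_i-1)-k_i(k_i-1).
\]

We estimate $b_i$. If $m_i=1$ then $b_i=0$. If $m_i=2$ and $p_i$ is not a satellite, then $b_i=2>\frac49m_i^2$. If $m_i\ge3$ and $p_i$ is not a satellite, then
\[
b_i\ge m_i(m_i-1)-\tfrac14(m_i^2-1)\ge\tfrac49m_i^2 .
\]
If $m_i\ge2$ and $p_i$ is a satellite, then
\[
b_i\ge m_i(m_i-1)-\tfrac14m_i(m_i+2)\ge\tfrac49m_i^2-\tfrac89m_i .
\]
Together with \eqref{sat} and \eqref{ones}, these give
\[
\tfrac49s_p\le\sum b_i+\tfrac89(m-r)\le\mu_-+m-1\le\mu_-+d-1 .
\]

Let $g_d$ be the leading form of $g$; it is squarefree. The family $z^2=t^dg(x/t,y/t)$ shows that our singularity occurs in a deformation of the singularity $z^2=g_d$. Its Milnor fibre therefore embeds, preserving orientation, in the Milnor fibre of $z^2=g_d$. So $\mu_-$ is at most the negative index of the latter. With $k=\lfloor d/2\rfloor$, the formulas above show that this index is
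\[
(d-1)^2-k(k-1)\le\tfrac14(d-1)(3d-1).
\]
It follows that $\frac49s_p\le\frac34(d^2-1)$.
\end{proof}

Most of the work is contained in the following proposition, in which $D$ may be reducible.

\begin{proposition}\label{key}
Let $\pi\colon Y\to\PP^2$ be a Galois cover. Assume that at least six irreducible components of $\pi^{-1}(D)$ lie over each component of $D$, and that
\begin{equation}\label{ptcond}
s_p<\tfrac49K_pd^2
\end{equation}
for each singular point $p$ of $D$. Then integral points on $\PP^2\setminus D$ are degenerate. Condition \eqref{ptcond} holds automatically when $K_p\ge4$.
\end{proposition}

\begin{proof}
The last assertion follows from Lemma \ref{single}, since $\frac{27}{16}<\frac{16}9$. For the first, we apply Lemma \ref{crit} on $\wt Y$ to
\[
N=\wt\pi^*\psi^*D=\sum\wt Z+\sum_{i,y}v_i(E_i)_y ,
\]
where $v_i$ is the coefficient of $E_i$ in $\psi^*D$. This divisor is nef, and $N^2=|G|d^2$. The divisors $\wt Z$ and $(E_i)_y$ are Cartier, and they intersect properly because $\psi^*D$ has normal crossings.

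First consider a divisor $\wt Z$, lying over a component $D'$ of degree $d'$. Let $q\ge6$ be the number of its conjugates. With the notation of Lemma \ref{total}, put $F=\sum m_i'E_i^*$, $s=\sum(m_i')^2$, and
\[
Z^\sharp=\wt Z+\tfrac1q\wt\pi^*F .
\]
The conjugates of $\wt Z$ are disjoint, and their sum is $\wt\pi^*(\psi^*D'-F)$. Hence
\[
\wt Z^2=\frac{|G|}q(d'^2-s),\qquad\wt Z\cdot\wt\pi^*F=\frac{|G|}qs,\qquad(\wt\pi^*F)^2=-|G|s,
\]
and so
\[
N\cdot Z^\sharp=\frac{|G|}qdd',\qquad(Z^\sharp)^2=\frac{|G|}q\Bigl(d'^2-\Bigl(1-\frac1q\Bigr)s\Bigr).
\]
In particular $2N\cdot Z^\sharp\le N^2$. Put $x=d'/d\in(0,1]$. Lemma \ref{total} gives $s\le2xd^2$, so
\[
\frac1{N^2}\int_0^2(N-tZ^\sharp)^2\,dt\ge2-\frac1q\Bigl[4x+\frac83\Bigl(2\Bigl(1-\frac1q\Bigr)x-x^2\Bigr)\Bigr].
\]
The expression in square brackets increases on $[0,1]$, and at $x=1$ it equals $\frac{20}3-\frac{16}{3q}$. This is $\frac{52}9<6$ for $q=6$, and it is less than $7$ for all $q$. So the right-hand side exceeds $1$, as required.

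Now consider $(E_i)_y$, where $\pi(y)=p$. Let $n_j\ge0$ be the coefficient of $E_i$ in $E_j^*$; it vanishes unless $p_j$ lies over $p$. Put
\[
\gamma=\sum n_j^2,\qquad\Theta=\gamma^{-1}\sum n_jE_j^* .
\]
Then $\Theta\ge E_i$ and $\Theta^2=-1/\gamma$. Also $N\cdot\Theta_y=0$, so \eqref{part} gives
\[
(N-t\Theta_y)^2=N^2\Bigl(1-\frac{t^2}{T^2}\Bigr),\qquad T=d\sqrt{K_p\gamma}.
\]
The integral of this over $[0,T]$ is $\frac23TN^2$. On the other hand, the Cauchy--Schwarz inequality and \eqref{ptcond} give
\[
v_i=\sum m_jn_j\le\sqrt{s_p\gamma}<\tfrac23T .
\]
So Lemma \ref{crit} applies, and the proposition follows by Chevalley--Weil.
\end{proof}

To pass from degeneracy to finiteness, call an integral curve $C\not\subseteq D$ \emph{special} if the normalization of $C\setminus D$ is $\mathbb A^1$ or $\Gm$. By Siegel's theorem, if integral points are degenerate and there is no special curve, then integral points are finite.

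\begin{lemma}\label{curves}
Let $C$ be a special curve. The normalization of an irreducible component of $\pi^{-1}(C)$ can be written as $\phi\colon\PP^1\to Y$, with $\phi^{-1}(\pi^{-1}(D))\subseteq\{0,\infty\}$, in such a way that
\begin{enumerate}
\item[(a)] the degree of $\pi\phi\colon\PP^1\to C$ divides $|G_{\phi(0)}\cap G_{\phi(\infty)}|$, and
\item[(b)] $G_{\phi(0)}$ and $G_{\phi(\infty)}$ generate $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Deleting a point from $\mathbb A^1$ if necessary, we get a connected \'etale cover of $\Gm$. Such a cover is a power map $\Gm\to\Gm$. Its group is the stabilizer in $G$ of the chosen component, and it fixes $0$ and $\infty$. This gives (a).

The connectedness theorem of Fulton and Hansen \cite{FH} states that if $V$ is a complete irreducible variety and $V\to\PP^2\times\PP^2$ has image of dimension greater than $2$, then the inverse image of the diagonal is connected. Taking $V=\PP^1\times Y$, we see that $\PP^1\times_{\PP^2}Y$ is connected. This fibre product is the union of the graphs of the maps $g\phi$, $g\in G$. Since $G$ acts freely outside $\pi^{-1}(D)$, the graphs of $g\phi$ and $g'\phi$ meet only if $g^{-1}g'$ fixes $\phi(0)$ or $\phi(\infty)$. This gives (b).
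\end{proof}

We come to the main theorem.

\begin{theorem}\label{main}
Let $D\subseteq\PP^2$ be a geometrically irreducible curve over a number field, and let $\pi\colon Y\to\PP^2$ be a Galois cover with group $G$, \'etale outside $D$.
\begin{enumerate}
\item[(a)] If $G$ has no fixed point on $Y$, then integral points on $\PP^2\setminus D$ are degenerate.
\item[(b)] If there are no points $y,y'\in Y$ such that $G_y$ and $G_{y'}$ generate $G$, then integral points on $\PP^2\setminus D$ are finite.
\end{enumerate}
\end{theorem}

\begin{proof}
The hypothesis of (b) implies that of (a), and by Lemma \ref{curves} it excludes special curves. So it suffices to prove (a). We verify the hypotheses of Proposition \ref{key}.

The meridians form a single conjugacy class $\mathcal C$, which generates $G$. We claim that $|\mathcal C|\ge6$; then $\pi^{-1}(D)$ has at least six components. If $|\mathcal C|=1$, then $G$ fixes every point of $\pi^{-1}(D)$, contrary to assumption.

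Suppose that $2\le|\mathcal C|\le5$. Let $\overline G$ be the permutation group induced by $G$ on $\mathcal C$ by conjugation. It is transitive, and it is generated by one conjugacy class, consisting of at most $|\mathcal C|$ elements that have fixed points. In the list of transitive groups of degree at most $5$, this excludes the regular groups, the dihedral group of order $8$, $\mathcal S_4$, $\mathcal S_5$, and the alternating group of degree $5$. The remaining groups are $\mathcal S_3$, the alternating group of degree $4$, and the affine groups of orders $10$ and $20$ on five points. In each of them, two nontrivial elements that fix different points generate a transitive subgroup. Hence any two distinct elements of $\mathcal C$ generate a subgroup that is transitive on $\mathcal C$. Such a subgroup contains $\mathcal C$, so it equals $G$. But $\pi^{-1}(D)$ is connected, being the support of an ample divisor, so two components with different meridians meet. Their common point is fixed by $G$. This contradiction proves the claim.

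It remains to check \eqref{ptcond} at a singular point $p$ with $K_p\in\{2,3\}$. Each component $Z$ of $\pi^{-1}(D)$ meets $\pi^{-1}(p)$, and does so only at points fixed by $\sigma_Z$. Moreover $\sigma_Z$ acts nontrivially on $\pi^{-1}(p)$, because its conjugates generate $G$. So $K_p=3$, and each $Z$ contains exactly one of the three points $y_1,y_2,y_3$ over $p$.

We now use the Hodge index theorem, in the manner of Nori \cite{N}. Let $F=\sum_{p_i\text{ over }p}m_iE_i^*$, and put
\[
B_j=F_{y_j}+\sum_{Z\ni y_j}\wt Z\qquad(j=1,2,3).
\]
These divisors are disjoint and conjugate, and their sum is $\wt\pi^*(\wt D+F)$. Therefore
\[
3B_j^2=|G|(\wt D+F)^2=|G|\Bigl(d^2-\sum_{p'\ne p}s_{p'}\Bigr).
\]
Two disjoint divisors cannot both have positive self-intersection, so $\sum_{p'\ne p}s_{p'}\ge d^2$. By Lemma \ref{total}, $s_p\le2d(d-1)-d^2<d^2$. This implies \eqref{ptcond}.
\end{proof}

For simply branched covers one can also dispense with the irreducibility of $D$.

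\begin{corollary}\label{simple}
Let $f\colon X\to\PP^2$ be simply branched of degree $n\ge4$, with branch curve $D$.
\begin{enumerate}
\item[(a)] If every fibre of $f$ has at least two points, then integral points on $\PP^2\setminus D$ are degenerate.
\item[(b)] If every fibre has more than $(n+1)/2$ points, then they are finite.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $Y$ to be the Galois closure. Every transposition is a meridian over every component of $D$, and there are at least six transpositions. The points of $f^{-1}(\pi(y))$ correspond to the orbits of $G_y$ on $\{1,\dots,n\}$. In (a), therefore, $G_y$ is intransitive and has index at least $n\ge4$, so Proposition \ref{key} applies. For (b), two subgroups with $a$ and $b$ orbits generate a subgroup with at least $a+b-n$ orbits. Here $a+b-n>1$, so Lemma \ref{curves} excludes special curves.
\end{proof}

\section{Generic Covers}

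In this section $f\colon X\to\PP^2$ is generic of degree $n$, with Galois closure $\pi\colon Y\to\PP^2$ and ramification curve $R$. Let $\kappa$ be the number of cusps of $D$, and let $L$ be the class of $f^*\OO(1)$. If $g$ is the genus of the inverse image of a general line, then $d=2n+2g-2$.

Every fibre has at least $n-2$ points, so Corollary \ref{simple} gives degeneracy for $n\ge4$ and finiteness for $n\ge6$. When $n=3$ the cusps are totally ramified, and we need a different divisor $N$.

\begin{proposition}\label{triple}
If $n=3$ and $9\kappa<2d^2$, then integral points on $\PP^2\setminus D$ are degenerate.
\end{proposition}

\begin{proof}
The surface $Y$ is smooth, and $\pi^*D=2(Z_1+Z_2+Z_3)$ for three conjugate smooth irreducible curves $Z_j$. They meet only at the $\kappa$ points over the cusps, where all three cross with distinct tangents. Since $Z_j\cdot\pi^*D=d^2$, we have $Z_j^2=\frac12d^2-2\kappa$.

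Blow up these $\kappa$ points. Let $Z_j'$ be the strict transforms and $\Gamma_1,\dots,\Gamma_\kappa$ the exceptional curves, and put
\[
N=\sum Z_j'+\tfrac34\sum\Gamma_i,\qquad w=\tfrac12d^2-\tfrac94\kappa>0 .
\]
Then
\[
N\cdot Z_j'=w,\qquad N\cdot\Gamma_i=\tfrac94,\qquad Z_j'^2=w-\tfrac34\kappa,\qquad N^2=3w+\tfrac{27}{16}\kappa .
\]
In particular $N$ is nef. We have $N^2=\frac32d^2-\frac{81}{16}\kappa>\frac38d^2$, which exceeds $\frac{33}4$ if $d\ge6$. Otherwise $d=4$ and $\kappa\le3$, so $N^2\ge\frac{141}{16}>\frac{33}4$ again. Hence
\begin{align*}
\int_0^{3/2}(N-tZ_j')^2\,dt&=N^2+\tfrac38w>N^2,\\
\int_0^{3/2}(N-t\Gamma_i)^2\,dt&=\tfrac32N^2-\tfrac{99}{16}>\tfrac34N^2 .
\end{align*}
So Lemma \ref{crit} applies, with $T_j=\frac32$ for every component.
\end{proof}

Next we look more closely at special curves. Let $C$ be one, let $\phi$ be as in Lemma \ref{curves}, and let $e=\deg(\pi\phi)^*\OO(1)$. Let $x_1,\dots,x_n\colon\PP^1\to X$ be the lifts of $\pi\phi$. We call $0$ and $\infty$ the \emph{ends}.

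At an end $a$, partition $\{1,\dots,n\}$ into \emph{blocks} according to the value of $x_i(a)$. These are the orbits of $G_{\phi(a)}$. Apart from singletons there is at most one pair, or there are two pairs (a \emph{node end}), or there is one triple (a \emph{cusp end}). For $i\ne j$ in the same block, let $z$ be the coordinate in the local normal form of $f$, and put
\[
z_i=z\circ x_i,\qquad\lambda_{ij}(a)=\ord_a(z_i-z_j)>0 .
\]
Put $\lambda_{ij}(a)=0$ for indices in different blocks, and let $\Lambda_{ij}=\lambda_{ij}(0)+\lambda_{ij}(\infty)$. The local forms show that
\begin{equation}\label{degR}
\deg x_i^*R=\sum_{j\ne i}\Lambda_{ij}.
\end{equation}
Finally, let $\nu(a)$ be the order at $a$ of the pull-back of the maximal ideal of $\pi\phi(a)$.

\begin{lemma}\label{ends}
\leavevmode
\begin{enumerate}
\item[(a)] We have $\nu(a)\le e$, with equality only if $C$ is a line.
\item[(b)] At a node end with pairs $\{i,j\}$ and $\{k,l\}$, we have $\nu(a)=2\min\{\lambda_{ij}(a),\lambda_{kl}(a)\}$. At a cusp end, the least value $\mu(a)$ of the three nonzero $\lambda_{ij}(a)$ is attained at least twice, and $\nu(a)\ge2\mu(a)$.
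\item[(c)] For every nonempty proper subset $I$ of $\{1,\dots,n\}$,
\[
\sum_{i\in I,\ j\notin I}\Lambda_{ij}\ge e .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The linear forms vanishing at $\pi\phi(a)$ form a two-dimensional space. They pull back to binary forms of degree $e$, not all zero, that vanish to order at least $\nu(a)$ at $a$. This gives (a).

At a node, $z_i^2$ and $z_k^2$ are the pull-backs of local coordinates on $\PP^2$, and $z_j=-z_i$, $z_l=-z_k$. At a cusp the three $z_i$ have sum zero, so each has order at least $\mu(a)$. The local coordinates pull back, up to sign, to their second and third elementary symmetric functions. This gives (b).

For (c), write $f_*\OO_X=\OO\oplus\mathcal E^\vee$. By Lazarsfeld \cite[Proposition 1.2]{La}, $\mathcal E(-1)$ is globally generated. Hence every line subsheaf of $(\pi\phi)^*\mathcal E^\vee$ has degree at most $-e$. The maps $x_i$ embed the algebra $\mathcal A=(\pi\phi)^*f_*\OO_X$ into $\OO_{\PP^1}^n$, with equality away from the ends. Near an end, $\mathcal A$ is the product over the blocks $B$ of the algebras $\OO[z]/\prod_{i\in B}(z-z_i)$.

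Let $\varepsilon\in\OO^n$ be the characteristic function of $I$. The resultant of $\prod_{i\in B\cap I}(z-z_i)$ and $\prod_{j\in B\setminus I}(z-z_j)$ lies in the ideal that these two polynomials generate. So it multiplies the $B$-component of $\varepsilon$ into $\mathcal A$. Thus $\OO(-\Delta)\varepsilon\subseteq\mathcal A$, where
\[
\Delta=\sum_{a}\ \sum_{i\in I,\ j\notin I}\lambda_{ij}(a)[a].
\]
The induced map $\OO(-\Delta)\to\mathcal A/\OO=(\pi\phi)^*\mathcal E^\vee$ is nonzero. Therefore $\deg\Delta\ge e$.
\end{proof}

\begin{theorem}\label{generic}
Let $D$ be the branch curve of a generic cover of degree $n$, defined over a number field.
\begin{enumerate}
\item[(a)] If $n\ge4$, or if $n=3$ and $9\kappa<2d^2$, then integral points on $\PP^2\setminus D$ are degenerate.
\item[(b)] If $n\ge5$, then they are finite.
\end{enumerate}
\end{theorem}

\begin{proof}
It remains only to exclude special curves when $n=5$. Suppose there is one. Form a bipartite graph whose vertices are the blocks at $0$ and the blocks at $\infty$. Its edges are the five indices, each joining the two blocks that contain it. The graph is connected by Lemma \ref{ends}(c), and each end has at least three blocks. So the graph is a tree, and each end has exactly three blocks. In particular $0$ is a node end or a cusp end.

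Let $i$ lie in a block at $0$ that is not a singleton. Deleting the edge $i$ splits the tree into two parts. Let $I$ consist of $i$ together with the edges of the part containing the block of $i$ at $\infty$. The only block that meets both $I$ and its complement is the block of $i$ at $0$, and it meets $I$ in $\{i\}$. So Lemma \ref{ends}(c) gives $\sum_{j\ne i}\lambda_{ij}(0)\ge e$.

If $0$ is a node end, this yields $\nu(0)\ge2e$, which is impossible. If $0$ is a cusp end, choose $i$ so that both nonzero terms equal $\mu(0)$. Then $\nu(0)\ge2\mu(0)\ge e$, so $C$ is a line. A tree has no multiple edges, so $G_{\phi(0)}\cap G_{\phi(\infty)}$ is trivial, and $e=1$ by Lemma \ref{curves}(a). This contradicts $e\ge\nu(0)\ge2\mu(0)\ge2$.
\end{proof}

\begin{example}
Part (b) is false for $n=4$. Let $X\subseteq\PP^1\times\PP^2$ be the surface
\[
x(t^4+1)+yt^3+zt=0 .
\]
Its branch curve is dual to the image of the immersion $t\mapsto(t^4+1:t^3:t)$. This immersion identifies only the pairs $\{0,\infty\}$ and $\{s,-s\}$ with $s^4=-1$. No quartic of the net has a quadruple root, and none has double roots at both points of such a pair. Hence $X\to\PP^2$ is generic. The curve $D$ is
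\[
256x^6-192x^4yz-27x^2(y^4+z^4)-6x^2y^2z^2-4y^3z^3=0 ,
\]
and the points $(0:1:\pm2^j)$ are integral over $\mathbb Z[1/2]$.
\end{example}

A general projection does not behave in this way. Projections of planes and quadrics have empty or conic branch curves, for which integral points are potentially dense, and the next theorem settles all other surfaces. The use of unit equations and cross ratios in its proof follows \cite{Z} and \cite{CGMP}.

\begin{theorem}\label{proj}
Let $X\subseteq\PP^r$ be a smooth surface of degree $n\ge3$ over a number field. For all centers of projection in a dense open subset of the Grassmannian, the branch curve $D$ of the projection $X\to\PP^2$ has the following properties.
\begin{enumerate}
\item[(a)] Integral points on $\PP^2\setminus D$ are degenerate.
\item[(b)] They are finite if and only if $X$ is not a cubic scroll.
\end{enumerate}
\end{theorem}

\begin{proof}
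We may assume that $X$ spans $\PP^r$ and that the projection is generic. By Theorem \ref{generic} we may also assume $n\le4$. By the classification of surfaces of low degree, $X$ is one of the following:
\begin{itemize}
\item a cubic in $\PP^3$, or a cubic scroll in $\PP^4$;
\item a quartic in $\PP^3$, an intersection of two quadrics in $\PP^4$, a Veronese surface in $\PP^4$ or $\PP^5$, or a rational quartic scroll in $\PP^5$.
\end{itemize}
The cubic surface has $d=6$ and $\kappa=6$, and the cubic scroll has $d=4$ and $\kappa\le3$. So (a) follows from Theorem \ref{generic}(a).

For the cubic scroll, $D$ has a cusp, since otherwise the three curves $Z_j$ would be disjoint although their sum is ample. The tangent line at a cusp meets the quartic $D$ in at most two points. It therefore contains infinitely many integral points for suitable $k$ and $S$. In the other cases we assume that a special curve $C$ exists and derive a contradiction.

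\smallskip
\emph{Cubic surfaces.} Write the equation of $X$ as $z^3+uz+w=0$, where $u$ and $w$ are ternary forms of degrees $2$ and $3$. The $z_i$ are then global sections of $(\pi\phi)^*\OO(1)$. The ratio $(z_1-z_2)/(z_1-z_3)$ maps $\Gm$ to $\PP^1\setminus\{0,1,\infty\}$, so it is constant. Hence the three $\lambda_{ij}(a)$ have a common value $\mu(a)\ge0$ at each end, and $\mu(0)+\mu(\infty)=e$.

By Lemma \ref{ends}, $2\mu(a)\le\nu(a)\le e$, so equality holds at both ends. Thus $C$ is a line, and $\pi\phi\colon\PP^1\to C$ is totally ramified at $0$ and $\infty$. The pull-back $-z_1z_2z_3$ of $w$ has order at least $3e/2$ at both ends. So the cubic form $w|_C$ has two multiple zeros, and it vanishes identically. This means that the plane $z=0$, which is the polar plane of the center, contains a line of $X$. But $X$ contains only finitely many lines, and the polar map of a smooth cubic is surjective. So this does not happen for a general center.

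\smallskip
\emph{Quartics other than scrolls.} Here $R$ is numerically equivalent to $\frac d4L$, and $d\ge6$. By \eqref{degR}, $\sum_{j\ne i}\Lambda_{ij}=de/4$ for every $i$. It follows that
\[
\Lambda_{12}=\Lambda_{34},\qquad\Lambda_{13}=\Lambda_{24},\qquad\Lambda_{14}=\Lambda_{23}.
\]
A triple block at one end would then force a block of size four at the other, which is impossible. By Lemma \ref{ends}(c), at least two of the three displayed values are nonzero. So both ends are node ends, say with pairs $\{1,2\},\{3,4\}$ at $0$ and $\{1,3\},\{2,4\}$ at $\infty$. Now Lemma \ref{ends} gives $2\Lambda_{12}\le e$ and $2\Lambda_{13}\le e$. This contradicts $\Lambda_{12}+\Lambda_{13}=de/4\ge3e/2$.

\smallskip
\emph{Quartic scrolls.} Let $t\colon X\to\PP^1$ be the ruling and $F$ the class of a fibre, so that $R\sim L+2F$. The map $(t,f)$ embeds $X$ in $\PP^1\times\PP^2$. Hence $t\circ x_i$ and $t\circ x_j$ agree only at the ends, and they agree there to order $\lambda_{ij}(a)$. The cross ratio of these four functions omits $0,1,\infty$ on $\Gm$, so it is constant. Thus
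\[
\lambda_{12}(a)+\lambda_{34}(a)=\lambda_{13}(a)+\lambda_{24}(a)=\lambda_{14}(a)+\lambda_{23}(a).
\]
So every block other than a singleton is a triple, on which the three $\lambda_{ij}(a)$ are equal. By Lemma \ref{ends}(c) we may assume that the triples are $\{1,2,3\}$ at $0$ and $\{1,2,4\}$ at $\infty$. Taking $I=\{3\}$ and $I=\{4\}$ in that lemma gives $e\le2\mu(a)\le\nu(a)\le e$ at both ends. So $C$ is a line and $\mu(a)=e/2$.

By \eqref{degR}, $\deg x_i^*F$ is zero for $i=3,4$ and positive for $i=1,2$. Since $L\cdot F=1$, the hyperplane section $f^{-1}(C)$ has just one component that is not a fibre. It therefore consists of two fibres $F_3,F_4$ and a smooth conic $Q$, which is the image of both $x_1$ and $x_2$. The double cover $Q\to C$ is ramified at $x_1(0)\in Q\cap F_3$ and at $x_1(\infty)\in Q\cap F_4$. Hence the center of projection, a plane in $\PP^5$, passes through the point where the tangents to $Q$ at these two points meet. It also lies in the hyperplane that cuts out $Q+F_3+F_4$.

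We have $Q\in|L-2F|$ and $h^0(L-2F)=2$. So the triples $(Q,F_3,F_4)$ form a family of dimension at most $3$. For each triple, the admissible planes form a family of dimension $4$. As the planes in $\PP^5$ form a variety of dimension $9>7$, a general center is not of this kind.
\end{proof}

\section{The Nevanlinna Case}

Theorem \ref{RV} has an analytic part \cite{RV1}. If $V$ is a complex projective variety and $h\colon\mathbb C\to V$ is holomorphic with Zariski-dense image, then under the same hypotheses on $N$ and the $\Gamma_j$,
\[
\sum_j\beta(N,\Gamma_j)\,m_h(r,\Gamma_j)\le(1+\epsilon)T_{h,N}(r)
\]
for all $r>0$ outside a set of finite Lebesgue measure.

\begin{theorem}
Theorems \ref{main}, \ref{generic} and \ref{proj}, Proposition \ref{key} and Corollary \ref{simple} hold over $\mathbb C$, with the following changes. Degeneracy of integral points is replaced by the assertion that no holomorphic map $\mathbb C\to\PP^2\setminus D$ has Zariski-dense image. Finiteness is replaced by the assertion that every such map is constant.
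\end{theorem}

\begin{proof}
A holomorphic map $\mathbb C\to\PP^2\setminus D$ lifts to $Y\setminus\pi^{-1}(D)$, because $\mathbb C$ is simply connected. In each case of degeneracy we exhibited a compactification of this surface with a nef and big divisor $N=\sum c_j\Gamma_j$, supported on the boundary, such that $\beta(N,\Gamma_j)>c_j$ for all $j$. The lift $h$ omits the boundary, so the First Main Theorem gives
\[
T_{h,N}(r)=\sum c_jm_h(r,\Gamma_j)+O(1).
\]
If $h$ had dense image, then $T_{h,N}(r)$ would tend to infinity, since $N$ is big. This would contradict the inequality of Ru and Vojta.

By Picard's theorem, a nonconstant holomorphic map to $\PP^2\setminus D$ whose image is not dense takes its values in a special curve. Conversely, every special curve receives such a map. The arguments of Sections 2 and 3 concerning special curves are geometric and remain valid over $\mathbb C$, so the remaining assertions follow.
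\end{proof}

\end{document}
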